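\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ep}{\varepsilon}
\newtheorem{ethm}{Theorem}[section]
\newtheorem{ecor}[ethm]{Corollary}
\newtheorem{eprop}[ethm]{Proposition}
\newtheorem{elem}[ethm]{Lemma}
\theoremstyle{definition}
\newtheorem{edefi}[ethm]{Definition}
\theoremstyle{remark}
\newtheorem{erem}[ethm]{Remark}

\begin{document}
\title{Rigidity of singular solutions of the Caffarelli-Kohn-Nirenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Extremals of the Caffarelli-Kohn-Nirenberg inequality are radial exactly in the Felli-Schneider region. We prove that in this whole region, boundary curve included, and in every dimension $d\ge2$, all positive solutions of the Euler-Lagrange equation in $\R^d\setminus\{0\}$ are radial. Nothing is assumed on their energy or on their behaviour at the origin and at infinity. Beyond the curve, we bound the asymmetry of all solutions with the optimal rate. The proof is a two-point maximum principle, which allows one to replace the sphere by any closed manifold $M$ with the same lower Ricci bound. It also describes isolated singularities, and it classifies the constant scalar curvature metrics conformal to $\Sp^1\times M$ when $M$ is a positive Einstein manifold.
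\end{abstract}

\section{Introduction and main results}
\subsection{The CKN equation}
Let $d\ge2$, $a<a_c=\frac{d-2}2$ and $a<b<a+1$. Set
$$
n=\frac d{1+a-b},\qquad p=\frac{2n}{n-2},\qquad \nu=\frac{n-2}2,\qquad \alpha=\frac{a_c-a}\nu .
$$
The pair $(n,\alpha)$ ranges over $(d,\infty)\times(0,\infty)$. The inequality of Caffarelli, Kohn and Nirenberg~\cite{CKN} (CKN in short) reads
\begin{equation}\label{ckn}
\Big(\int_{\R^d}|x|^{-bp}|v|^p\,dx\Big)^{2/p}\le C_{a,b}\int_{\R^d}|x|^{-2a}|\nabla v|^2dx .
\end{equation}
It has positive extremals~\cite{CW}. Once normalized, they solve
\begin{equation}\label{el}
-\operatorname{div}(|x|^{-2a}\nabla v)=|x|^{-bp}v^{p-1}\quad\text{in }\R^d\setminus\{0\}.
\end{equation}
Write $v(x)=\alpha^\nu|x|^{-\alpha\nu}u(s,\theta)$, with $s=\alpha\log|x|$ and $\theta=x/|x|\in M=\Sp^{d-1}$. Then~\eqref{el} becomes
\begin{equation}\label{cyl}
-\partial_{ss}u-\alpha^{-2}\Delta_\theta u+\nu^2u=u^{p-1}\quad\text{in }\R\times M,
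\end{equation}
and the extremals of~\eqref{ckn} become the minimizers of
$$
\mathcal Q_\alpha(u)=\|u\|_p^{-2}\int\big((\partial_su)^2+\alpha^{-2}|\nabla_\theta u|^2+\nu^2u^2\big).
$$
Throughout, solutions are of class $\mathcal C^2$. The positive solutions depending on $s$ only are determined, up to translation, by the constant $H=\frac12u'^2-\frac{\nu^2}2u^2+\frac1pu^p\le0$. For $H=0$ one finds the bubble $u_*=(\nu(\nu+1))^{\nu/2}(\cosh s)^{-\nu}$. For $H<0$ one finds the Fowler solutions, which are constant or periodic. The corresponding functions $v$ are singular at the origin and have infinite energy.

\subsection{Rigidity in the Felli-Schneider region}
Felli and Schneider~\cite{FS} showed that extremals can be radial only if
\begin{equation}\label{fs}
\alpha\le\alpha_{FS}:=\sqrt{\frac{d-1}{n-1}} .
\end{equation}
Under~\eqref{fs}, Dolbeault, Esteban and Loss~\cite{DEL} proved that the bubbles are the only positive solutions of finite energy. Dupaigne, Gentil and Zugmeyer~\cite[Thm.~1.7]{DGZ} obtained the sharp inequality and its extremals from an integrated curvature-dimension condition on a weighted sphere.\footnote{Their theorem has to be read with condition~\eqref{fs}, which is what its proof uses. The equivalence with $\alpha\le1$ stated in~\cite[Lemma~1.9]{DGZ} fails, for instance for $d=4$, $n=6$, $\alpha=0.9$.} Fan, Li and Zhang~\cite{FLZ} have recently extended the symmetry of extremals to the $L^p$ version of~\eqref{ckn}.

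For solutions which are not singular at the origin, the energy assumption was removed for small $n$ in~\cite{CP,CMR}, and in the range~\eqref{fs} by Li, Liu and Wu~\cite{LLW}. In all these results the only solution is the bubble. Singular solutions have been studied by moving planes or spheres: see Caffarelli, Gidas and Spruck~\cite{CGS} for $a=b=0$, and~\cite{JLX,HLW} for equations with weights. The natural range of that method is $a\ge0$, that is $\alpha\le\frac{d-2}{n-2}$. Our main result covers singular solutions in the optimal range.

\begin{edefi}[Admissible cross-sections]
A closed connected Riemannian manifold $(M,g)$ of dimension $m=d-1$ is admissible if $m\ge2$ and $Ric\ge(m-1)g$, or if it is a circle of length at most $2\pi$.
\end{edefi}
Such a manifold has diameter at most $\pi$ (Myers) and spectral gap at least $m$ (Lichnerowicz). From now on, $M$ is admissible.

\begin{ethm}[Rigidity of all positive solutions]\label{main}
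Let $n>d\ge2$ and $0<\alpha\le\alpha_{FS}$. Every positive solution of~\eqref{cyl} depends on $s$ only, and so is a bubble or a Fowler solution.

Moreover, all positive solutions of~\eqref{el} are radial if and only if~\eqref{fs} holds.
\end{ethm}

The same proof gives information on the other side of the curve.

\begin{ethm}[Size of the symmetry breaking]\label{beyond}
Let $n>d\ge2$. There is $K=K(n,M)$ such that, for $\alpha_{FS}<\alpha\le1$, every positive solution of~\eqref{cyl} satisfies
$$
\|\nabla_\theta\log u\|_\infty^2\le K(\alpha-\alpha_{FS}).
$$
If $M=\Sp^{d-1}$, the positive minimizers of $\mathcal Q_\alpha$ satisfy the reverse inequality with another constant $K>0$.
\end{ethm}

\begin{ecor}[Extremals on the cylinder and on its quotients]\label{sob}
Let $n>d$, $\alpha\le\alpha_{FS}$ and $T>0$. On $\R\times M$ and on $(\R/T\mathbf Z)\times M$, every minimizer of $\mathcal Q_\alpha$ depends on $s$ only.
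\end{ecor}
The case of $\R\times\Sp^{d-1}$ is the theorem of~\cite{DGZ} quoted above.

\begin{ecor}[Isolated singularities]\label{local}
Let $n>d$ and $\alpha\le\alpha_{FS}$. If $v>0$ solves~\eqref{el} in a punctured ball centered at $0$, there is a positive radial solution $v_0$ in $\R^d\setminus\{0\}$ such that $v(x)/v_0(x)\to1$ as $x\to0$.
\end{ecor}

\subsection{The conformal case}
When $n=d$, that is $a=b$, we have $\alpha_{FS}=1$, and the solutions of~\eqref{el} with $\alpha\le1$ are classified in~\cite{CGS,JLX}. Those proofs use the conformal group of the sphere. Ours does not.

\begin{ethm}[The case $n=d$]\label{yamabe}
Let $n=d\ge3$ and $0<\alpha\le1$. Every positive solution of~\eqref{cyl} with $\log u$ bounded depends on $s$ only.
\end{ethm}

\begin{erem}
\begin{itemize}
\item If $Ric=(d-2)g$ and $\alpha=1$, then~\eqref{cyl} is the Yamabe equation. So the constant scalar curvature metrics conformal to $(\R/T\mathbf Z)\times M$ have the same conformal factors as for the round sphere, where they were listed by Schoen~\cite{Sc}. In particular, for every $T$, the Yamabe constants of the two products differ by the factor $(|M|/|\Sp^{d-1}|)^{2/d}$. Petean~\cite{Pe} proved this in the limit $T\to\infty$.
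\item Some assumption on $u$ is needed here, because of the off-center bubbles of $\R^d$. We do not treat unbounded $\log u$ when $n=d$.
\end{itemize}
\end{erem}

Our method is to double the variables and couple the two points by reflection, as in Ishii and Lions~\cite{IL} and Andrews and Clutterbuck~\cite{AC}. The two points move at different speeds, whose ratio imitates the Kelvin transform and cancels the nonlinearity. Let $f=-\nu^{-1}\log u$. When $a=b=0$, the method of moving spheres amounts to lowering $B$ to $0$ in the inequality
\begin{equation}\label{spheres}
\cosh\big(f(s,\theta)-f(s',\theta')\big)\le(1+B)\cosh(s-s')-B\cos \operatorname{dist}(\theta,\theta').
\end{equation}
We show that a corrected form of~\eqref{spheres} obeys a maximum principle up to $\alpha=\alpha_{FS}$, although the equation is no longer invariant under the corresponding inversions.

Section~\ref{s2} contains the two-point inequality, and Section~\ref{s3} the construction of the barriers. Theorems~\ref{main} and~\ref{beyond} and the corollaries are proved in Section~\ref{s4}, and Theorem~\ref{yamabe} in Section~\ref{s5}. The appendix gives an additional computation needed when $d=2$. The letters $c,K$ denote positive constants which may change from line to line.

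\section{A two-point inequality on cylinders}\label{s2}
Let $\kappa>0$, and let $\Sigma$ be a closed connected $m$-manifold with $Ric\ge(m-1)\kappa$ and diameter less than $\pi/\sqrt\kappa$. For $z,z'\in\R\times\Sigma$, let $\sigma$ be the difference of their first coordinates and $r$ the distance between their projections on $\Sigma$. Set
$$
X=\cosh\sigma-1,\qquad Y=1-\cos(\sqrt\kappa\,r)\in[0,2),\qquad
\ee=\Big(\tanh\frac\sigma2,\ \frac1{\sqrt\kappa}\tan\frac{\sqrt\kappa\,r}2\Big).
$$
A \emph{profile} is a smooth function $Z(X,Y)$ which vanishes at the origin, is positive elsewhere, and satisfies $Z_Y\ge0$. We define $\omega(\sigma,r)\ge0$ by $\cosh\omega=1+Z$. Away from the origin, we let
$$
\E_\kappa[Z]=\sinh\omega\Big(Z\Delta\omega+\frac{2\nabla^2\omega(\ee,\ee)}{|\ee|^2}-\nu\sinh\omega\,(|\nabla\omega|^2-1)\Big)+(m-1)\kappa Z_Y\big(Z(1-Y)-Y\big).
$$
On functions of $(\sigma,r)$, the operators $\nabla$ and $\Delta$ are those of the Euclidean plane.

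\begin{elem}[Two-point inequality]\label{two}
Let $f\in\mathcal C^2(\R\times\Sigma)$ solve
\begin{equation}\label{eqf}
\Delta f=\nu(|\nabla f|^2-\gamma^{-2})+h,\qquad h=h_0e^{-2f},
\end{equation}
with constants $\gamma\ge1$ and $h_0\ge0$. If $f(z)-f(z')-\omega$ has a local maximum $\mu\ge0$ at a pair $z\ne z'$, then at this pair
$$
\E_\kappa[Z]\ge-h(z')\,\mu\sinh\omega .
$$
\end{elem}
\begin{proof}
Assume first that $r>0$, and join the projections of $z'$ and $z$ by a minimizing geodesic. Its product with $\R$ is a flat strip, in which $z-z'=(\sigma,r)$. Since $\omega$ is nondecreasing in $r$, the maximum persists if the distance is replaced by the length of any smooth variation of this geodesic. First variations show that $\nabla f(z)$ and $\nabla f(z')$ are tangent to the strip and equal to $\nabla\omega$.

Now move $z$ and $z'$ along geodesics, with speeds $e^{\omega/2}$ and $e^{-\omega/2}$, in the following directions.
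\begin{itemize}
\item The opposite directions $\pm\ee$. The squared speed of $(\sigma,r)$ is $2Z+4$.
\item The same direction, tangent to the strip and orthogonal to $\ee$. The squared speed of $(\sigma,r)$ is $2Z$.
\item The directions of $m-1$ parallel orthonormal fields $N_i$ normal to the strip. Use the variation fields $JN_i$, where $J''+\kappa J=0$, $J(0)=e^{-\omega/2}$ and $J(r)=e^{\omega/2}$. The first variations of length vanish, and the second variations add up to at most
$$
(m-1)\int_0^r(J'^2-\kappa J^2)=2(m-1)\sqrt\kappa\,\frac{\cosh\omega\cos(\sqrt\kappa r)-1}{\sin(\sqrt\kappa r)} .
$$
\end{itemize}
We add the $m+1$ second order conditions. Since $\sinh\omega\,\partial_r\omega=\sqrt\kappa\sin(\sqrt\kappa r)Z_Y$, we get
$$
e^\omega\Delta f(z)-e^{-\omega}\Delta f(z')\le\frac{2\E_\kappa[Z]}{\sinh\omega}+2\nu\sinh\omega\,(|\nabla\omega|^2-1).
$$
This also holds if $r=0$. Indeed $\omega$ is then smooth and even in $r$, any geodesic through the common projection may be used, and each normal direction contributes $2\kappa ZZ_Y/\sinh\omega$.

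By~\eqref{eqf}, the left-hand side equals $2\nu\sinh\omega(|\nabla\omega|^2-\gamma^{-2})+e^{-\omega}h(z')(e^{-2\mu}-1)$. The last term is at least $-2\mu h(z')$, and the lemma follows.
\end{proof}

\section{Barriers at the Felli-Schneider threshold}\label{s3}
We set
$$
k=\alpha_{FS}^{-2}=\frac{n-1}m,\qquad \ep=k-1,\qquad\lambda=mk=n-1,\qquad \xi=\frac X{X+2},\qquad\zeta=\frac Y{2-Y},
$$
so that $|\ee|^2=\xi+\zeta/\kappa$. We use profiles of the form
\begin{equation}\label{form}
Z=AX+\beta Y,\qquad A=1+B+\delta_0,\qquad\beta=B+CY-D\xi,
\end{equation}
with constants $B>0$, $\delta_0\ge0$, $0\le C\le B$ and $0\le D\le B/3$. Inequality~\eqref{spheres} corresponds to $\delta_0=C=D=0$.

\begin{eprop}[Two families of barriers]\label{bar}
Let $n>d$. There is $B_1>0$ with the following property. For each $B_*>B_1$ there are profiles $Z_B^+$ ($B_1\le B\le B_*$) and $Z_B^-$ ($0<B\le B_1$) of the form~\eqref{form}, with coefficients continuous in $B$, such that $Z^+_{B_*}\ge B_*(X+Y)$, $Z^+_{B_1}\le Z^-_{B_1}$ and
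\begin{equation}\label{strict}
\E_\kappa[Z_B^\pm]\le\big(-cB+K(k-\kappa)\big)Z_B^\pm\qquad\text{for }k/2\le\kappa\le k.
\end{equation}
The constants $c,K$ depend only on $n,d,B_*$.
\end{eprop}

We first compute $\E_k$. Let
$$
U=AX,\quad V=\beta Y,\quad\delta=A-1-\beta,\quad t=1-\frac Y2,\quad w=\frac2{Z+2},\quad\rho=\frac{k\xi}{k\xi+\zeta},\quad\eta=1-\rho .
$$
The last four quantities lie in $[0,1]$, and $2tY\le1$. We shall often use
\begin{equation}\label{id}
\xi=\frac U{U+2A},\qquad \rho Y=2k\eta t\xi\le\frac{ktU}A .
\end{equation}

\begin{elem}[Computation of $\E_k$]\label{master}
For the profile~\eqref{form}, $\E_k[Z]\le\E_0+\E_C+\E_D$, where
\begin{align*}
\E_0&=V(\delta-\ep nt\beta)-\delta U(\lambda-w\eta)+\ep^2w\eta t\beta U-kw\delta\rho V,\\
\E_C&=CY\big\{Z[\lambda(2t-1)+4kt]-(\lambda-k)Y-2k(n-w)tV+2k\eta(2t-1+2wt)\big\},\\
\E_D&=-DY(1-\xi)\big\{\tfrac12(Z+2\rho)(1-3\xi)+2w\rho-(n-w)U\big\}.
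\end{align*}
Moreover $|\E_\kappa[Z]-\E_k[Z]|\le K(k-\kappa)Z$ for $k/2\le\kappa\le k$, where $K$ depends only on $n$, $d$ and an upper bound for $A$.
\end{elem}
\begin{proof}
Let $E=|\nabla Z|^2-Z(Z+2)$ and $\mathcal H=\nabla^2Z(\ee,\ee)-\frac{2-w}{2Z}(\ee\cdot\nabla Z)^2$. By the chain rule,
\begin{equation}\label{poly}
\E_\kappa[Z]=Z(\Delta Z-Z-1)-\frac{n-w}2E+\frac{2\mathcal H}{|\ee|^2}+(m-1)\kappa Z_Y\big(Z(1-Y)-Y\big).
\end{equation}
Take $\kappa=k$. Then $\xi/|\ee|^2=\rho$, $\zeta/|\ee|^2=k\eta$ and
$$
X_\sigma^2=X(X+2),\quad X_{\sigma\sigma}=1+X,\quad Y_r^2=2ktY,\quad Y_{rr}=k(1-Y),\quad\ee\cdot\nabla X=X,\quad\ee\cdot\nabla Y=Y.
$$
Fix a point. Let $Z_0$ be the profile obtained by freezing $\beta$ at that point, and let $q=Z-Z_0$, which vanishes there. The terms of~\eqref{poly} which are quadratic in $\nabla q$ are nonpositive. So at that point
\begin{equation}\label{lin}
\E_k[Z]\le\E_k[Z_0]+\mathcal Lq,
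\end{equation}
where
$$
\mathcal Lq=Z\Delta q-(n-w)\nabla Z_0\cdot\nabla q+\frac2{|\ee|^2}\big[\nabla^2q(\ee,\ee)-(2-w)\,\ee\cdot\nabla q\big]+(\lambda-k)q_Y\big(Z(1-Y)-Y\big).
$$
For $Z_0$ we find
\begin{gather*}
\Delta Z_0-Z-1=A-1-V+k(\beta-V),\qquad E=2U(A-1-V)+kV(2\beta-V)-V(V+2),\\
\mathcal H=\tfrac w2Z-A\xi-\beta\zeta=-\tfrac w2\big[\xi((A-1)Z+V)+\zeta(\beta Z+V)\big].
\end{gather*}
Insert this in~\eqref{poly} and use $n=\lambda+1$. The terms without a factor $w$ add up to $V(\delta-\ep nt\beta)-\lambda\delta U+(k+1)V$. Writing $(k+1)V=\frac w2(k+1)V(Z+2)$, we obtain
$$
\E_k[Z_0]=V(\delta-\ep nt\beta)-\lambda\delta U+w\big[(\delta-\ep\beta)(\eta U-\rho V)+\ep V(\rho+U/2)\big].
$$
This equals $\E_0$, because $1+\beta=A-\delta$ and, by~\eqref{id}, $\rho V(A+U/2)=k\eta t\beta U$. Next, $q_Y=CY$ and
\begin{align*}
\Delta q&=kCY(6t-1)-\tfrac12DY(1-\xi)(1-3\xi),&\nabla Z_0\cdot\nabla q&=2kCYtV-DYU(1-\xi),\\
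\nabla^2q(\ee,\ee)&=CY\zeta(6t-1)-\tfrac12DY\xi(1-\xi)(5-3\xi),&\ee\cdot\nabla q&=2CYt\zeta-DY\xi(1-\xi).
\end{align*}
Hence $\mathcal Lq=\E_C+\E_D$.

Finally, $\mathcal H$ does not depend on $\kappa$. The formulas above, with $2t\zeta=Y\le2$, show that $|\mathcal H|\le K(\xi+\zeta)Z$. The other terms of~\eqref{poly} are affine in $\kappa$ with slope $O(Z)$, since $YZ_Y\le KV$. This gives the last claim.
\end{proof}

\begin{elem}[Large values of $B$]\label{large}
Let $n>d$ and $\ep/n<B_1<B_*$. Take $\delta_0=4\tau$, $C=\tau$ and $D=0$. If $\tau>0$ is small enough, then $\E_k[Z]\le-(n-2)\tau Z$ for all $B\in[B_1,B_*]$.
\end{elem}
\begin{proof}
We have $wU\le\min(2,2A\xi)\le Y+2At\xi$, and $\eta(Y+2kt\xi)=Y$ by~\eqref{id}. So $w\eta U\le Y\max(1,A/k)$. Since $nB>\ep$ and $knB>\ep(1+B)$, we get for small $\tau$
$$
-\ep nt\beta V+\ep^2w\eta t\beta U\le-\ep\beta tY\big[n\beta-\ep\max(1,A/k)\big]\le-c\,tY,
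$$
with $c$ independent of $\tau$. As $\delta=\tau(4-Y)$ and $k\le\lambda$, the other terms of $\E_0+\E_C$ add up to at most
$$
\tau\big\{-\lambda(4-6tY)U+4wU-2(\lambda-1)V+KtY\big\}.
$$
Now $4wU\le(4-6tY)U+12tY$ and $4-6tY\ge1$. Thus $\E_k[Z]\le-(\lambda-1)\tau Z+(K\tau-c)tY$.
\end{proof}

\begin{elem}[Small values of $B$, $d\ge3$]\label{small}
Let $n>d\ge3$ and $0<B\le\frac12$. Take $\delta_0=\ep B$, $C=\frac{2\ep B^2}{3\lambda}$ and $D=0$. Then $\E_k[Z]\le-cBZ$, with $c$ independent of $B$.
\end{elem}
\begin{proof}
Here $\lambda\ge2k$, $n>3$, $2C\le B$ and $\delta=\ep B-CY\ge0$. Using $w(V+2\eta)\le2$, we have $\E_0+\E_C\le I+II$, where
\begin{align*}
I&=V(\delta-\ep nt\beta)+CY\big\{V[-\lambda+2t(k-\ep\lambda)]-2\lambda+2t(\lambda+3k)\big\},\\
II&=U\big\{-(\lambda-1)\delta+\ep^2t\beta+CY[\lambda(2t-1)+4kt]\big\}+2kC\rho Y(1-2t).
\end{align*}
In $I$, use $V\delta\le\ep B^2Y+(\ep-1)CYV$ and $k-\ep\lambda\le1$. The coefficient of $CYV$ is then at most $k-\lambda<0$. Since $\beta\ge B$ and $2(\lambda+3k)\le5\lambda$,
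$$
I\le\ep B^2Y\Big(1-nt-\frac43+\frac{10}3t\Big)=-\ep B^2Y\Big(\frac{1-t}3+(n-3)t\Big)\le-cBV.
$$
In $II$, use $t\beta\le B$, $2tY\le1$ and $\rho Y(1-2t)\le kU/8$, which follows from~\eqref{id}. We get
$$
II\le U\Big(-(\lambda-k)\ep B+(\lambda+2k)C+\frac{k^2C}4\Big)\le\ep BU\Big(-k+\frac23+\frac k{24}\Big)\le-\frac{\ep BU}4 .\qedhere
$$
\end{proof}

In dimension two we also use the parameter $D$. The next lemma is proved in the appendix.

\begin{elem}[Small values of $B$, $d=2$]\label{plane}
Let $n>d=2$ and $j=\ep/n$. Take $\delta_0=kjB$, $C=\frac{jB^2}2$ and $D=\frac{\ep^2B}{3k^2}$. There are $B_1>j$ and $c>0$ such that $\E_k[Z]\le-cBZ$ for $0<B\le B_1$.
\end{elem}

\begin{proof}[Proof of Proposition~\ref{bar}]
Take $Z_B^-$ from Lemma~\ref{small}, with $B_1=\frac12>\ep/n$, or from Lemma~\ref{plane}. Take $Z_B^+$ from Lemma~\ref{large}. The coefficients of $Z^-_{B_1}$ satisfy $C>0$ and $\delta_0>D$, and $\xi Y\le X$. Hence $Z_{B_1}^+\le Z_{B_1}^-$ if $\tau$ is small. The last claim of Lemma~\ref{master} gives~\eqref{strict}.
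\end{proof}

\section{Rigidity for the CKN equation}\label{s4}
\subsection{Lowering the barriers}
\begin{elem}[Universal bounds]\label{apriori}
Let $n>d$ and $0<\alpha_0\le\alpha\le1$. There is $K=K(n,M,\alpha_0)$ such that any positive solution of~\eqref{cyl} in $(s_0-1,s_0+1)\times M$ satisfies $u+|\nabla\log u|\le K$ on $\{s_0\}\times M$. If $u$ is a positive solution in $\R\times M$, then also
$$
|\log u(s,\theta)-\log u(s',\theta')|\le\nu|s-s'|+K.
$$
\end{elem}
\begin{proof}
The bound on $u$ is the usual blow-up estimate. If it failed, rescaling around points given by the doubling lemma of~\cite{PQS} would produce a bounded positive solution of $-\Delta u=u^{p-1}$ in $\R^d$. There is none: for $d\ge3$ this is the theorem of Gidas and Spruck~\cite{GS}, as $2<p<\frac{2d}{d-2}$, and for $d=2$ positive superharmonic functions are constant. Harnack's inequality and interior gradient estimates then bound $\nabla\log u$.

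Let $\bar u(s)$ be the mean of $u$ over $M$. The function $y=\bar u'/\bar u$ satisfies $y'\le\nu^2-y^2$ on $\R$. Thus $|y|\le\nu$, since otherwise $y$ would blow up in finite forward or backward time. It remains to note that $|\log(u/\bar u)|\le K$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{main} and~\ref{beyond}]
Let $\alpha\le1$, let $u$ be a positive solution and let $f=-\nu^{-1}\log u$. Take $\kappa\in[k/2,k]$ with $\kappa<\alpha^{-2}$. If this is impossible, $\alpha-\alpha_{FS}$ is bounded below and Lemma~\ref{apriori} gives the upper bound of Theorem~\ref{beyond}.

Choose $\gamma\in(1,2)$ with $\gamma^2\alpha^2\kappa<1$, and give the cylinder the metric $\gamma^2(ds^2+\alpha^2g)$. We are in the setting of Section~\ref{s2}, with $\sigma=\gamma(s-s')$. The function $f$ solves~\eqref{eqf} with $h=u^{p-2}/(\nu\gamma^2)$. By Lemma~\ref{apriori}, $h$ is bounded and $F=f(z)-f(z')$ satisfies
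\begin{equation}\label{growth}
|F|\le K(|\sigma|+r),\qquad|F|\le|\sigma|/\gamma+K.
\end{equation}
Hence $\cosh F-1\le B_*(X+Y)$ for some $B_*>B_1$ which depends only on $n$, $M$ and $\min(\alpha,\alpha_{FS})$.

For a profile of the form~\eqref{form}, let $R(Z)=\sup_{z\ne z'}(\cosh F-1)/Z$. We claim that, for $c_0>0$,
\begin{equation}\label{gap}
\E_\kappa[Z]\le-c_0Z\ \text{ and }\ R(Z)>1\quad\Longrightarrow\quad R(Z)\ge1+c_0/\|h\|_\infty .
\end{equation}
Indeed, $\mu=\sup(F-\omega)$ is then positive. Since $\omega\ge|\sigma|$ and $\gamma>1$, \eqref{growth} shows that $\mu$ is finite and that $\sigma$ is bounded along a maximizing sequence. Translate $f$ in $s$ along this sequence and subtract constants. By elliptic estimates, a subsequence converges in $\mathcal C^2_{loc}$ to a solution of~\eqref{eqf}, with some $h_0\ge0$. For this limit the supremum $\mu$ is attained, at a pair $z\neq z'$, while $\|h\|_\infty$ and $R(Z)$ have not increased. At that pair,
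$$
\mu\sinh\omega\le\cosh(\omega+\mu)-\cosh\omega\le(R(Z)-1)Z .
$$
Lemma~\ref{two} gives $c_0Z\le\|h\|_\infty(R(Z)-1)Z$, which is~\eqref{gap}.

Let $B_0=K(k-\kappa)/c$, with the constants of~\eqref{strict}, and suppose that $B_0<B_1$. The functions $B\mapsto R(Z_B^\pm)$ are continuous, and $R(Z^+_{B_*})\le1$. The gap in~\eqref{gap} is locally uniform for $B>B_0$, so these functions cannot cross the value $1$ there. We obtain successively $R(Z^+_{B_1})\le1$, $R(Z^-_{B_1})\le1$, and $R(Z_B^-)\le1$ for all $B\in(B_0,B_1]$. Taking $\sigma=0$ and $r\to0$ yields $|\nabla_\theta f|^2\le\gamma^2\alpha^2\kappa B\le B$. Therefore
$$
|\nabla_\theta f|^2\le K(k-\kappa).
$$
If $B_0\ge B_1$, this estimate follows from Lemma~\ref{apriori}. Now let $\kappa\to\min(k,\alpha^{-2})$. We get $\nabla_\theta f=0$ if $\alpha\le\alpha_{FS}$, and the upper bound of Theorem~\ref{beyond} otherwise.

It remains to prove optimality. Let $M=\Sp^{d-1}$ and $\vartheta=k-\alpha^{-2}>0$. Minimizers of $\mathcal Q_\alpha$ exist for all $\alpha>0$~\cite{CW}, so the first part shows that $\mathcal Q_*=\min\mathcal Q_{\alpha_{FS}}$ is attained at $u_*$. As in~\cite{FS}, consider $\phi=u_*\theta_1/\cosh s$, which solves the linearization of~\eqref{cyl} at $u_*$ when $\alpha=\alpha_{FS}$. The function $\tau\mapsto\mathcal Q_{\alpha_{FS}}(u_*+\tau\phi)$ is smooth near $0$ and even, so it equals $\mathcal Q_*+O(\tau^4)$. Thus
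$$
\mathcal Q_\alpha(u_*+\tau\phi)\le\mathcal Q_*+K\tau^4-c\vartheta\tau^2,\qquad\text{whence}\qquad\min\mathcal Q_\alpha\le\mathcal Q_*-c\vartheta^2 .
$$
If $u>0$ minimizes $\mathcal Q_\alpha$, then
$$
c\vartheta^2\le\mathcal Q_{\alpha_{FS}}(u)-\mathcal Q_\alpha(u)=\vartheta\,\frac{\|\nabla_\theta u\|_2^2}{\|u\|_p^2}\le\vartheta\,\frac{\mathcal Q_*}{\nu^2}\,\|\nabla_\theta\log u\|_\infty^2 .
$$
This is the lower bound of Theorem~\ref{beyond}. It also gives a nonradial solution for every $\alpha>\alpha_{FS}$.
\end{proof}

\begin{erem}\label{linear}
With $h=0$, the same proof shows that positive solutions of $-\partial_{ss}u-\alpha^{-2}\Delta_\theta u+\nu^2u=0$ depend on $s$ only when $\alpha\le\alpha_{FS}$.
\end{erem}

\subsection{Extremals and isolated singularities}
\begin{proof}[Proof of Corollary~\ref{sob}]
If $u$ is a minimizer, so is $|u|$. By elliptic regularity and the strong maximum principle, a multiple of $u$ is a positive solution of~\eqref{cyl}. Lift it to $\R\times M$ and apply Theorem~\ref{main}.
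\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
After changing $s$ into $-s$, the function $u$ solves~\eqref{cyl} for large $s$. If $s_i\to\infty$, then by Lemma~\ref{apriori} a subsequence of $u(\cdot+s_i)/\bar u(s_i)$ converges in $\mathcal C^2_{loc}$. The limit is positive, and it depends on $s$ only, by Theorem~\ref{main} or Remark~\ref{linear}. Hence $|u-\bar u|+|\nabla(u-\bar u)|=o(\bar u)$. The mean $H$ over $M$ of
$$
\tfrac12\big((\partial_su)^2-\alpha^{-2}|\nabla_\theta u|^2-\nu^2u^2\big)+\tfrac1pu^p
$$
is independent of $s$, so
\begin{equation}\label{ode}
\bar u''=\nu^2\bar u-(1+o(1))\bar u^{p-1},\qquad\bar u'^2=2H+\nu^2\bar u^2-\tfrac2p\bar u^p+o(\bar u^2).
\end{equation}
As in~\cite{CGS}, there are two cases.

If $\liminf\bar u=0$, then $H=0$, because $|\bar u'|\le K\bar u$. So $|\bar u'|\ge\nu\bar u/2$ whenever $s$ is large and $\bar u$ is small, and $\bar u$ decays exponentially. Then $\bar u''=(\nu^2+O(e^{-cs}))\bar u$, and $e^{\nu s}\bar u$ has a positive limit. Thus $u$ is equivalent to a translate of $u_*$.

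If $\liminf\bar u>0$, the limits of translates of $u$ are Fowler solutions, so $H<0$. Let $\Psi=\bar u^{p/2}$ and $\psi=\|u(s,\cdot)-\bar u(s)\|_{L^2(M)}$. We use~\eqref{ode} for $\Psi$. For $\psi$ we use~\eqref{cyl}, the spectral gap and $\nu^2+m\alpha^{-2}\ge n^2/4$. Where $\psi>0$, this gives
$$
\frac{\Psi''}\Psi=\frac{n^2}4-(p-1)\bar u^{p-2}+\frac{p(p-2)H}{2\bar u^2}+o(1),\qquad\frac{\psi''}\psi\ge\frac{n^2}4-(p-1)\bar u^{p-2}-o(1).
$$
For large $s$, the bounded function $y=\psi/\Psi$ therefore satisfies $y''+2(\Psi'/\Psi)y'\ge cy$ where it is positive. By the maximum principle it decays exponentially. By elliptic estimates, so do $u-\bar u$ and its gradient, and the errors in~\eqref{ode} are $O(e^{-cs})$.

If $H$ is the energy of the constant solution, $\bar u$ converges to that constant. Otherwise, use action-angle variables near the periodic orbit of energy $H$. The action of $(\bar u,\bar u')$ and the derivative of its angle are constant up to $O(e^{-cs})$. So $\bar u$ is asymptotic to a single Fowler solution.
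\end{proof}

\section{Rigidity in the conformal case}\label{s5}
\begin{proof}[Proof of Theorem~\ref{yamabe}]
Now $k=1$ and $\ep=0$. We use the notation of Section~\ref{s4} with $\gamma=1$ and $\kappa\in[\frac12,1)$. Since $f$ is bounded, so are $h$ and $\nabla f$, and again $\cosh F-1\le B_*(X+Y)$. Fix $X_0>\sup(\cosh F-1)$ and $B_0\in(0,B_*)$. For $X\le X_0$ and $B\in[2B_0,2B_*]$, let
$$
Z=X+\beta S,\qquad S=X+Y,\qquad\beta=B-\tau e^{L\chi},\qquad\chi=X+\iota Y.
$$
We choose $\iota\in(0,1)$ and $L$ below. Then we take $\tau>0$ so small that $\beta\ge B/2$ and $Z_Y>0$.

Freezing $\beta$ gives a profile $Z_0$ with $\delta=0$, so $\E_1[Z_0]=0$. Since $2/|\ee|^2=(X+2)(2-Y)/S$, inequality~\eqref{lin} reads
$$
\E_1[Z]\le-\tau Le^{L\chi}S\,(\mathcal A+L\mathcal G),\qquad \mathcal G=Z|\nabla\chi|^2+\frac{(X+2)(2-Y)}S\chi^2,
$$
where
\begin{multline*}
\mathcal A=Z\Delta\chi+\frac{2Z}S\nabla S\cdot\nabla\chi-(n-w)\nabla Z_0\cdot\nabla\chi\\
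+\frac{(X+2)(2-Y)}S\big[(1+w)\chi-\xi-\iota\zeta\big]+(m-1)\iota\big(Z(1-Y)-Y\big).
\end{multline*}
View $\mathcal A$ and $\mathcal G$ as functions of $(X,Y,\beta)\in[0,X_0]\times[0,2]\times[B_0,2B_*]$. They are bounded, and continuous where $S>0$. The function $\mathcal G$ is positive except at $(X,Y)=(0,0)$ and $(0,2)$. Near the first point, $\mathcal A=6\chi/S+O(S)\ge\iota$. At the second, $\mathcal A=2\beta-m\iota(2\beta+2)$, which is positive if $\iota$ is small. Hence $\mathcal A+L\mathcal G\ge c$ for $L$ large, and $\E_1[Z]\le-cZ$.

As in Lemma~\ref{master}, $|\mathcal H|\le K(\xi+\zeta)Z$, so that $\E_\kappa[Z]\le-cZ$ for $\kappa$ close to $1$. Define $R(Z)$ as the supremum over the pairs with $X\le X_0$. Since $F>\omega$ implies $X\le\sup(\cosh F-1)<X_0$, the proof of~\eqref{gap} applies. Lowering $B$ from $2B_*$ to $2B_0$ gives $|\nabla_\theta f|^2\le2B_0$, and $B_0$ is arbitrary.
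\end{proof}

\appendix
\section{Appendix: the barriers in dimension two}
\begin{proof}[Proof of Lemma~\ref{plane}]
Here $\lambda=k$ and $n=k+1$. Near $B=j$, the quotient $(\E_0+\E_C+\E_D)/(X+Y)$ is Lipschitz in $B$, uniformly in $(X,Y)$. So it suffices to prove that $\E_0+\E_C+\E_D\le-cBZ$ for $0<B\le j$. Set
$$
\ell=B/j\in(0,1],\qquad G=1-w\eta=(1-w)+w\rho\in[0,1],\qquad\beta_0=B+CY,\qquad\Upsilon=\ep jB .
$$
Since $1+kj=k-j$, we have $\delta\ge\delta_0-CY\ge jB(k-j)=j(A-1)$. Also $A\le1+jn=k$. Together with~\eqref{id}, these bounds give
\begin{equation}\label{facts}
\ep^2(A-1)\le k^2\delta,\qquad\xi\le\frac{wU}2,\qquad Y(U+2\rho)=\eta\big[YU+2kt\xi(U+2)\big]\ge2\eta U .
\end{equation}

$\bullet$ \emph{The three terms.} The last two terms of $\E_0$ add up to $w\rho V\big[\frac{\ep^2}k(A+\frac U2)-k\delta\big]\le\frac{\ep^2}k\rho V$. Hence
\begin{equation}\label{a0}
\E_0\le V(\delta-\ep nt\beta)-(\delta_0-CY)(\ep+G)U+\frac{\ep^2}k\beta_0\rho Y .
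\end{equation}
For $\E_C$, we use $w(V+2\eta)=2-w(U+2\rho)$, then~\eqref{id}, \eqref{facts} and $5t(1-2t)\le1-t$:
\begin{equation}\label{aC}
\E_C\le kCY\big[V(6t-1-2nt)+8t-2\big]+2kCU\Big[(1-t)(6t-1)+\frac k{5A}(1-t)-2t(1-G)\Big].
\end{equation}
Next,
$$
\E_D\le DY\big[-\tfrac12Z-\rho(1+2w)+(n-w)U+\xi(2Z+6\rho)\big].
$$
We have $\xi(2Z+6\rho)\le U[2(1-w)+3w\rho]$ by~\eqref{facts}, and $(1-w)\rho Y\le ktUG$ by~\eqref{id}. So
\begin{equation}\label{aD}
\E_D\le-\tfrac12DYV-3D\rho Y+DU\big[(1-t)(2k-1+6G)+2ktG\big].
\end{equation}

$\bullet$ \emph{The first terms of~\eqref{a0} and~\eqref{aC}.} Their sum is $Y\varphi(\beta)$, where
$$
\varphi(y)=y(A-1-y)-\ep nty^2+kC\big[yY(6t-1-2nt)+8t-2\big].
$$
Since $2kC=\delta_0B$ and $\ep nB^2-4\delta_0B=j\ep^2B^2$,
$$
\varphi(\beta_0)\le-j\ep^2B^2t+CY\beta_0\big[kj-1-k+2k(1-\ep)t\big]\le-j\ep^2B^2t .
$$
Indeed the bracket is nonpositive at $t=0$ and at $t=1$, as $kj\le\ep$. Moreover, since $(k+2)j\le k$,
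$$
-\varphi'(\beta_0)=B-\delta_0+(k+2)CY+2t\big[\ep n\beta_0+k(\ep-1)CY\big]\le B+2\ep nB(1+2j^2)t .
$$
The function $\varphi$ is concave and $Y\xi\le(1-t)U/A$. Therefore
\begin{equation}\label{aV}
Y\varphi(\beta)\le-j\ep^2B^2tY+DB(1-t)U+2\ep n(1+2j^2)DB\,\frac{t(1-t)U}A .
\end{equation}

$\bullet$ \emph{The terms in $\rho Y$.} Their coefficient is $\frac{\ep^2}k\beta_0-3D=\frac{\ep^2}k\big(\frac\ep kB+CY\big)$. By~\eqref{id}, their sum with the last term of~\eqref{aV} is at most
$$
\Upsilon U\,\frac{\ep n}k\,t\,\frac{1+\Gamma B(1-t)}A,\qquad\text{where }\ \Gamma=\frac kn+\frac{2n}{3k}(1+2j^2).
$$
As $k/n=(1+j)/2$, the inequality $\Gamma\le2+j$ is equivalent to $13j^2\le1+12j$, which holds. Since $A=1+B(1+kj)$, the last fraction is at most $1+B(1-t)(1-\ep j)_+$. Finally $\frac nk\,\ep j(1-\ep j)\le\frac12$, so the sum is at most
$$
\Upsilon U\Big[\Big(k-\frac1k\Big)t+\frac\ell2t(1-t)\Big].
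$$

$\bullet$ \emph{Collecting the terms.} We have $\delta_0=\frac k\ep\Upsilon$, $2C=\frac\ell n\Upsilon$ and $D=\frac n{3k^2}\Upsilon$. Since $B/A$ increases with $B$, also
$$
(2k-1)D\le\frac34\Upsilon,\qquad DB\le\frac\ell{3n}\Upsilon,\qquad\frac{2k^2C}{5A}\le\frac{kn}{5(k^2+3)}\Upsilon\le\frac14\Upsilon .
$$
We obtain $\E_0+\E_C+\E_D\le-j\ep^2B^2tY-D(1-t)V+\Upsilon U\Phi$, where
\begin{multline*}
\Phi=-\frac tk-\ep(1-t)-G\Big[\frac k\ep-\frac{2n}{k^2}(1-t)-\frac{2n}{3k}t\Big]\\
+\ell\Big[\Big(\frac{13}2-\frac6n\Big)t(1-t)-\frac{2k}nt(1-G)+\frac{1-t}n\Big(G-\frac23\Big)\Big].
\end{multline*}
The first two terms are at most $-cBV$. It remains to show that $\Phi<0$ for $(t,G,\ell)\in[0,1]^3$. As $\Phi$ is affine in $G$ and in $\ell$, we may take $G,\ell\in\{0,1\}$.

From $5(k^2-1)\le2k^3$ we get $\frac{2n}{k^2}\le\frac{4k}{5\ep}$. Also $\frac{2n}{3k}<\frac k\ep$. So the first bracket is positive, which settles the case $\ell=0$.

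For $\ell=1$, write $\Phi=(\frac{13}2-\frac6n)t(1-t)-Pt-Q(1-t)$. If $P,Q>0$, then $Pt+Q(1-t)\ge(\sqrt P+\sqrt Q)^2t(1-t)$, so it is enough that
$$
P+Q+2\sqrt{PQ}>\frac{13}2-\frac6n .
$$

If $G=0$, multiply this inequality by $n/k$. The right-hand side becomes $6+\frac n{2k}\le7$. The coefficients become $P'=2+\frac n{k^2}$ and $Q'=k-\frac1{3k}$. We have $P'+Q'\ge4$ and $P'Q'\ge\frac23(2k+1+\frac1k)\ge\frac83$, and $4+2\sqrt{8/3}>7$.

If $G=1$, then $P\ge\frac13+\frac1\ep$ and $Q\ge\ep+\frac k{5\ep}-\frac1{3n}\ge\ep+\frac1{5\ep}$. By the arithmetic-geometric mean inequality, $PQ\ge1+\frac\ep3+\frac1{5\ep^2}\ge\frac32$. Since $\frac6n\ge\frac{8-2\ep}3$,
$$
P+Q+2\sqrt{PQ}+\frac6n\ge3+\frac\ep3+\frac1\ep+\sqrt6\ge3+\frac2{\sqrt3}+\sqrt6>\frac{13}2 .\qedhere
$$
\end{proof}

{\footnotesize
\begin{thebibliography}{CMR}
\bibitem[AC]{AC} B. Andrews and J. Clutterbuck. Sharp modulus of continuity for parabolic equations on manifolds and lower bounds for the first eigenvalue. \emph{Anal. PDE} 6, 2013.
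\bibitem[CGS]{CGS} L. Caffarelli, B. Gidas and J. Spruck. Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth. \emph{Comm. Pure Appl. Math.} 42, 1989.
\bibitem[CKN]{CKN} L. Caffarelli, R. Kohn and L. Nirenberg. First order interpolation inequalities with weights. \emph{Compositio Math.} 53, 1984.
\bibitem[CMR]{CMR} G. Catino, D. D. Monticelli and A. Roncoroni. Rigidity of solutions to singular/degenerate semilinear critical equations. arXiv:2506.15611.
\bibitem[CP]{CP} G. Ciraolo and C. C. Polvara. On the classification of extremals of Caffarelli-Kohn-Nirenberg inequalities. arXiv:2410.09478.
\bibitem[CW]{CW} F. Catrina and Z.-Q. Wang. On the Caffarelli-Kohn-Nirenberg inequalities: sharp constants, existence (and nonexistence), and symmetry of extremal functions. \emph{Comm. Pure Appl. Math.} 54, 2001.
\bibitem[DEL]{DEL} J. Dolbeault, M. J. Esteban and M. Loss. Rigidity versus symmetry breaking via nonlinear flows on cylinders and Euclidean spaces. \emph{Invent. Math.} 206, 2016.
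\bibitem[DGZ]{DGZ} L. Dupaigne, I. Gentil and S. Zugmeyer. A conformal geometric point of view on the Caffarelli-Kohn-Nirenberg inequality. arXiv:2111.15383.
\bibitem[FLZ]{FLZ} S. Fan, G.-D. Li and J. Zhang. Symmetry and symmetry breaking for the general-$p$ Caffarelli-Kohn-Nirenberg inequality. arXiv:2611.38792.
\bibitem[FS]{FS} V. Felli and M. Schneider. Perturbation results of critical elliptic equations of Caffarelli-Kohn-Nirenberg type. \emph{J. Differential Equations} 191, 2003.
\bibitem[GS]{GS} B. Gidas and J. Spruck. Global and local behavior of positive solutions of nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 34, 1981.
\bibitem[HLW]{HLW} C.-H. Hsia, C.-S. Lin and Z.-Q. Wang. Asymptotic symmetry and local behaviors of solutions to a class of anisotropic elliptic equations. \emph{Indiana Univ. Math. J.} 60, 2011.
\bibitem[IL]{IL} H. Ishii and P.-L. Lions. Viscosity solutions of fully nonlinear second-order elliptic partial differential equations. \emph{J. Differential Equations} 83, 1990.
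\bibitem[JLX]{JLX} Q. Jin, Y. Y. Li and H. Xu. Symmetry and asymmetry: the method of moving spheres. \emph{Adv. Differential Equations} 13, 2008.
\bibitem[LLW]{LLW} K. Li, M. Liu and J. Wu. Symmetry and classification of positive solutions of some weighted elliptic equations. arXiv:2503.10272.
\bibitem[Pe]{Pe} J. Petean. Isoperimetric regions in spherical cones and Yamabe constants of $M\times S^1$. arXiv:0710.2536.
\bibitem[PQS]{PQS} P. Pol\'a\v cik, P. Quittner and P. Souplet. Singularity and decay estimates in superlinear problems via Liouville-type theorems, I. \emph{Duke Math. J.} 139, 2007.
\bibitem[Sc]{Sc} R. Schoen. Variational theory for the total scalar curvature functional for Riemannian metrics and related topics. \emph{Lecture Notes in Math.} 1365, 1989.
\end{thebibliography}}
\end{document}
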